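# Rakhmanov's theorem and bulk universality for multiple orthogonal polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multiple orthogonal polynomials attached to an oriented tree of intervals. This class includes Angelesco, Nikishin and mixed-type Nikishin systems. We assume only that each generating measure has an almost everywhere positive density. We prove the conjecture that every such Angelesco system belongs to the multiple Nevai class. For general trees we show that all ratio limits are meromorphic on the Riemann surface of the vector equilibrium problem, and we obtain ratio asymptotics in every one-cut direction. We also prove sine-kernel universality of the Christoffel–Darboux kernel at almost every point of the bulk.

## 1. Introduction

Álvarez-Fernández, Fidalgo and Mañas [1] derived the recurrence relations and the Christoffel–Darboux formula for mixed-type multiple orthogonal polynomials from a Gauss–Borel factorization. They stressed that their derivation applies to weights for which no Riemann–Hilbert problem is available. Two basic questions arise for such weights. Do ratios of neighbouring polynomials, and the recurrence coefficients, converge? Is the Christoffel–Darboux kernel universal?

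For one measure on an interval with almost everywhere positive density, both answers are yes. The first is Rakhmanov's theorem [23], later generalized by Remling [24]. The second follows from a theorem of Eichinger, Lukić and Simanek [13], after Lubinsky's breakthrough [19]. For several measures, the best results known to us are the following.

* **Angelesco systems.** Aptekarev, Denisov and Yattselev proved convergence of the recurrence coefficients for analytic nonvanishing weights in non-marginal directions [2], and in all directions for two such weights [3]. They later proved strong asymptotics in non-marginal directions under a uniform Szegő condition [4]. The case of almost everywhere positive densities is posed as an open problem by Aptekarev and Kozhan [5, §1.3] and recorded as a conjecture by Duits, Fahs and Kozhan [12, §1.3].
* **Nikishin and mixed-type systems.** Rakhmanov's theorem is known for multi-indices at bounded distance from the diagonal [6, 14, 18]. Related multi-level problems are treated in [17].
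* **Universality.** Sine-kernel limits are known for analytic or explicit weights, by Riemann–Hilbert analysis or explicit formulas; see for example [8, 10, 20]. We know of no counterpart of [13] or [19] for multiple orthogonality.

Theorem 1 below proves the conjecture, for any number of measures and all directions. Theorem 2 treats general trees and directions far from the diagonal. Theorem 3 proves universality under a local differentiability condition of the kind used in [13]. We do not treat touching intervals, or mass points outside the intervals.

The main difficulty is that the zeros need not fill the intervals. We overcome it with a local positivity statement (Lemma 7), which underlies all three theorems.

Several ideas come from earlier work. Systems generated by graphs and the counting of zeros go back to [7, 16], and the interlacing argument to [6]. Reflectionless limits are Remling's idea [24]. Our use of the Cauchy–Schwarz inequality is modelled on [21], and the rescaling of transfer matrices on [13].

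## 2. Results

Throughout, $\hat\sigma(z)=\int d\sigma(x)/(x-z)$, $z=x+iy$, and $\mathbf 1_p$ is a coordinate vector.

### Tree systems

Let $(V,E)$ be a finite tree with arbitrarily oriented edges. Each edge $e$ carries a nondegenerate compact interval $\Delta_e$ and a finite positive measure $\sigma_e$ on it. We always assume:

* edges with a common vertex carry disjoint intervals;
* $\sigma_e'>0$ almost everywhere on $\Delta_e$. The singular part of $\sigma_e$ is arbitrary.

Let $\mathrm{In}(v)$ and $\mathrm{Out}(v)$ be the sets of edges entering and leaving $v$, and let $\Omega_v=\mathbb C\setminus\bigcup_{e\in \mathrm{In}(v)}\Delta_e$. For $m\in\mathbb Z^V$, let $\mathcal L(m)$ be the space of families $\Psi=(\Psi_v)$, with $\Psi_v$ holomorphic in $\Omega_v$ and real on $\mathbb R\cap\Omega_v$, such that
$$\Psi_v-\hat\sigma_e\Psi_u\ \text{ is holomorphic near }\Delta_e\text{ for each }e=(u\to v),\qquad \Psi_v=O(z^{m_v-1})\text{ at }\infty. \tag{1}$$
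By Liouville's theorem, $\Psi_v$ is a polynomial plus the Cauchy transforms of the measures $\Psi_u\,d\sigma_e$, $e\in\mathrm{In}(v)$. Counting parameters and conditions gives $\dim\mathcal L(m)\ge\sum m_v$.

For $N\in\mathbb Z_{\ge0}^E$ put
$$m_v(N)=1+\sum_{\mathrm{Out}(v)}N_e-\sum_{\mathrm{In}(v)}(N_e+1).$$
Proposition 4 shows that $\mathcal L(m(N))$ is one-dimensional.

**Example A (Angelesco).** Take edges $0\to i$, $1\le i\le d$. Then $\Psi_0$ is a multiple of the monic polynomial $P_N$ of degree $|N|=\sum N_i$ with $\int x^kP_N\,d\sigma_i=0$ for $k<N_i$. These polynomials satisfy the nearest-neighbour recurrences [26]
$$zP_N=P_{N+\mathbf 1_j}+b_{N,j}P_N+\sum_i a_{N,i}P_{N-\mathbf 1_i},\qquad a_{N,i}=0\text{ if }N_i=0. \tag{2}$$
Reversing all edges gives the type I polynomials.

**Example B (mixed-type Nikishin).** Take measures $\sigma_j$, $-d_1<j<d_2$, and place them in this order on the path
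$$u_{d_1}\to\dots\to u_1\to v_1\to\dots\to v_{d_2}.$$
Define recursively $\langle\sigma_1,\dots,\sigma_k\rangle=\langle\sigma_2,\dots,\sigma_k\rangle^\wedge\,\sigma_1$. Put $w_{1,1}=w_{2,1}=1$, $w_{1,j+1}=\langle\sigma_{-1},\dots,\sigma_{-j}\rangle^\wedge$ and $w_{2,j+1}=\langle\sigma_1,\dots,\sigma_j\rangle^\wedge$. For nonincreasing positive multi-indices $\nu_1,\nu_2$ let
$$\mathcal H_i=\operatorname{span}\{x^kw_{i,j}:k<\nu_{i,j}\},\qquad m_{u_j}=\nu_{1,j},\quad m_{v_j}=-\nu_{2,j}.$$
For a polynomial $R$ and a measure $\varrho$, the function $(R\varrho)^\wedge-R\hat\varrho$ is a polynomial of degree less than $\deg R$. Induction along the path therefore shows that the conditions at the $u_j$ mean $\Psi_{u_1}\in\mathcal H_1$, and that the conditions at the $v_j$ mean that $\Psi_{u_1}d\sigma_0$ annihilates $\mathcal H_2$. For $|\nu_1|=|\nu_2|+1$, the function $\Psi_{u_1}$ is thus the mixed-type linear form of [1, 14].

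### The equilibrium problem

Let $C$ be the Gram matrix of the vectors $\mathbf 1_u-\mathbf 1_v$, $(u\to v)\in E$. It is positive definite. Its diagonal entries are $2$, and $C_{ee'}=\pm1$ for adjacent edges.

For $0\ne\theta\in[0,\infty)^E$ there are unique measures $\lambda_e$ on $\Delta_e$ of mass $\theta_e$, and constants $\ell_e$, such that
$$\Lambda_e(z)=\ell_e+\sum_{e'}C_{ee'}\int\log|z-t|\,d\lambda_{e'}(t)$$
has maximum $0$ on $\Delta_e$ and vanishes on $\operatorname{supp}\lambda_e$ [22, Ch. 5]. These potentials are continuous. Put $\Sigma_e=\{x\in\Delta_e:\Lambda_e(x)=0\}$. A *bulk point* of $e$ is a point near which $\lambda_e$ has a continuous positive density.

Write $\theta>0$ if all $\theta_e>0$. In that case, take one copy of the Riemann sphere for each vertex, and glue sheets $u$ and $v$ crosswise along $\operatorname{supp}\lambda_e$ for each $e=(u\to v)$. This gives a compact surface $\mathcal R_\theta$. We write $F_v$ for the restriction of a function $F$ to sheet $v$.

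Call $\theta>0$ *one-cut* if each $\Sigma_e$ is an interval equal to $\operatorname{supp}\lambda_e$. Then $\mathcal R_\theta$ has genus zero.

In Example A we also allow $\theta_i=0$, and we omit the corresponding sheets. By Lemma 2, $\Sigma_i$ is then a single point $x_i$, and $\mathcal R_\theta$ always has genus zero.

### The theorems

**Theorem 1.** *In Example A, let $|N|\to\infty$ and $N/|N|\to\theta$, where $\theta$ is any point of the closed simplex. Let $\chi$ be the conformal map of $\mathcal R_\theta$ onto the sphere with $\chi_0(z)=z+O(1/z)$. Put $B_i=\chi_i(\infty)$ if $\theta_i>0$, and $B_i=\chi_0(x_i)$ if $\theta_i=0$. Define $A_i$ by the partial fraction expansion $z=\chi+\sum_iA_i/(\chi-B_i)$. Then*
$$a_{N,i}\to A_i,\qquad b_{N,i}\to B_i,\qquad P_{N+\mathbf 1_i}/P_N\to\chi_0-B_i,$$
*the last locally uniformly off $\bigcup_j\Delta_j$.*

So the system belongs to the multiple Nevai class. In particular, the central limit theorem for polynomial linear statistics in [12, Theorem 1.2] applies to all these Angelesco ensembles.

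In the next two theorems the tree is arbitrary, and $N=N(n)$ satisfies $N/n\to\theta>0$.

**Theorem 2.** *Fix vertices $p\ne q$. Let $\Psi$ span $\mathcal L(m(N))$ and let $\tilde\Psi$ span $\mathcal L(m(N)+\mathbf 1_p-\mathbf 1_q)$. Put $f_v=\tilde\Psi_v/\Psi_v$, normalized by $f_p(z)\sim z$ at infinity.*

*(a) Every subsequence has a further subsequence along which $f_v\to F_v$ for all $v$, where $F$ is meromorphic on $\mathcal R_\theta$. The convergence is locally uniform off the intervals of the edges at $v$.*

*(b) If $\theta$ is one-cut, the whole sequence converges. The limit is the conformal map of $\mathcal R_\theta$ onto the sphere with $F_p(z)\sim z$ and $F_q(\infty)=0$.*

By Lemma 2, part (b) applies to Example B in each of the following cases:

* every $\theta>0$, if $d_1,d_2\le2$;
* every $\theta>0$, if $\Delta_{j-1}$ and $\Delta_{j+1}$ always lie on the same side of $\Delta_j$;
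* every geometry, if $\nu_{i,j}=n/d_i+o(n)$.

To define the kernel, put $m^0_v=\sum_{\mathrm{Out}(v)}N_e-\sum_{\mathrm{In}(v)}N_e$. For each vertex $p$ we have $m^0+\mathbf 1_p=m(N^p)$, where $N^p_e=N_e$ if $p$ lies on the tail side of $e$, and $N^p_e=N_e-1$ otherwise. Let $\Psi^p$ span the corresponding space, and let $Y=(\Psi^p_s)_{p,s\in V}$. For an edge $e=(u\to v)$ set
$$K_n(x_1,x_2)=\frac{\big(Y(x_2)^{-1}Y(x_1)\big)_{vu}}{x_1-x_2}.$$
Section 7 shows that $K_n$ is holomorphic near $\Delta_e\times\Delta_e$. For the middle edge of Example B it is the Christoffel–Darboux kernel of [1, 9]. In Example A it is the correlation kernel of the Angelesco ensemble on $\Delta_e$.

**Theorem 3.** *(a) Let $x_0$ be a bulk point of $e$ at which the distribution function of $\sigma_e$ has a derivative $\kappa\in(0,\infty)$. Almost every point of $\operatorname{supp}\lambda_e$ is of this kind. Put $d_n=\kappa K_n(x_0,x_0)$ and $x_j=x_0+\xi_j/d_n$, $j=1,2$. There are positive functions $\gamma_n$ near $x_0$ such that*
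$$\frac{\gamma_n(x_2)}{\gamma_n(x_1)}\,\frac{K_n(x_1,x_2)}{K_n(x_0,x_0)}\longrightarrow\frac{\sin\pi(\xi_1-\xi_2)}{\pi(\xi_1-\xi_2)}$$
*locally uniformly for $(\xi_1,\xi_2)\in\mathbb R^2$. Moreover $\liminf d_n/n\ge\lambda_e'(x_0)$.*

*(b) The measures $n^{-1}K_n(x,x)\,d\sigma_e(x)$ converge to $\lambda_e$ in total variation.*

The factors $\gamma_n$ cancel in all correlation determinants. Theorem 3 needs no one-cut assumption.

## 3. Tools

We use the following known results.

**(T1) Varying weights** ([15]; see also [25, §3.3]). Let $\sigma'>0$ a.e. on an interval $\Delta$. Let $w_n$ be positive and continuous, with $n^{-1}\log w_n\to\psi$ uniformly on $\Delta$. Let $Q_n$ be monic orthogonal polynomials for $w_nd\sigma$ with $n^{-1}\deg Q_n\to\theta>0$. Then the zero counting measures divided by $n$ tend to $\lambda$, and $n^{-1}\log\int Q_n^2w_nd\sigma\to c$. Here $\lambda$ has mass $\theta$, and $2\int\log|x-t|\,d\lambda(t)+\psi(x)\le c$ on $\Delta$, with equality on $\operatorname{supp}\lambda$.

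This extends to $\theta=0$, with $\lambda=0$ and $c=\max\psi$. The upper bound for the integral is trivial. For the lower bound, restrict to a small interval $I$ near a maximum of $\psi$. The case $w_n=1$ of (T1) gives $\int_IQ^2d\sigma\ge c_I^{1+\deg Q}$ for all monic $Q$, with $c_I>0$.

**(T2) Analytic external fields** [11]. If $\theta_e>0$ and $\Delta_e=[a,b]$, then $(z-a)(z-b)(\partial_z\Lambda_e)^2$ extends holomorphically across $\Delta_e$. In particular, $\lambda_e$ is absolutely continuous and its support is a finite union of intervals. All but finitely many points of the support are bulk points, and $\Sigma_e\setminus\operatorname{supp}\lambda_e$ is finite.

**(T3) Herglotz functions.** By this we mean holomorphic maps $G$ of the open upper half-plane $\mathbb C^+$ into itself. They have the exponential representation
$$\log G(z)=c+\frac1\pi\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\arg G(t+i0)\,dt .$$
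Convergence to a Herglotz function implies vague convergence of the representing measures and weak-* convergence of the boundary arguments. On bounded sets, $|G(z)|\le C|G(i)|/y$ and $\operatorname{Im}G(z)\ge cy\operatorname{Im}G(i)$. For a nonnegative harmonic function $U$ in $\mathbb C^+$, we have $U(z)\le|z+i|^2U(i)/y$, and $U(iy)/y$ is nonincreasing. These facts transfer to a half-disc of radius $R$ through the conformal map $z/(1+z^2/R^2)$.

The next lemma is a special case of Levinson's log-log theorem.

**Lemma 1.** *Let $U$ be subharmonic near the square $|x|+|y|\le R$, with $U\le M/|y|$ on its boundary, where $M>0$. Then $U\le8M/R$ for $|z|\le R/2$.*

*Proof.* On the two sides meeting at $\pm R$ we have $\operatorname{Re}(R\mp z)^{-1}=1/(2|y|)$. Apply the maximum principle to $U-2M\operatorname{Re}[(R-z)^{-1}+(R+z)^{-1}]$, which is bounded above. ∎

**Lemma 2.** *Suppose that $e$ or an adjacent edge has positive mass. Suppose that some real polynomial $g$ of degree at most $2$ satisfies $g''\,(C\theta)_e\le0$, and $C_{ee'}g>0$ on $\Delta_{e'}$ whenever $C_{ee'}\ne0$. Then $\Sigma_e=\operatorname{supp}\lambda_e$ is an interval if $\theta_e>0$, and $\Sigma_e$ is a point if $\theta_e=0$.*

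*Proof.* On $\Delta_e\setminus\operatorname{supp}\lambda_e$,
$$(g\Lambda_e')'(x)=\tfrac12g''(C\theta)_e-\sum_{e'}C_{ee'}\int\frac{g(t)\,d\lambda_{e'}(t)}{(t-x)^2}<0 .$$
Since $g>0$ on $\Delta_e$, the function $\Lambda_e$ has no interior local minimum there. So no open interval with both endpoints in $\Sigma_e$ can miss $\operatorname{supp}\lambda_e$. This gives both claims. ∎

In Example A take $g=1$. On a path, take $g$ linear if the neighbours of $\Delta_e$ lie on one side of it, and take $g$ concave if $(C\theta)_e\ge0$. Since $(C\theta)_e=\lim(m_u-m_v)/n$, this gives the cases listed after Theorem 2.

## 4. Zeros and interlacing

Let $0\ne\Phi\in\mathcal L(m)$, and let $T$ be a connected component of $\{v:\Phi_v\not\equiv0\}$. No edge leaves $T$, because the measures have infinite support. For an edge $e=(u\to v)$ of $T$, let $N_e^*$ be the number of sign changes of $\Phi_u$ inside $\Delta_e$. For $v\in T$, write $\Phi_v\sim cz^{k_v}$ at infinity, with $c\neq0$. Let $Z_v$ be $m_v-1-k_v$ plus the number of zeros of $\Phi_v$ in $\Omega_v$.

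Call $\sum Z_v-\sum N_e^*$ the *excess*. It is nonnegative. It is at least $2$ if some $\Phi_v$, $v\in T$, has a nonreal or multiple zero.

**Lemma 3.** *We have $Z_v\le m_v-1+\sum(N_e^*+1)$, where the sum is over the edges of $T$ entering $v$. Consequently the excess is at most $\sum_{v\in T}m_v-1$.*

*Proof.* If no edge of $T$ enters $v$, then $\Phi_v$ is a polynomial and the claim is clear. Otherwise put $J=\sum(N_e^*+1)$ and suppose the claim fails. Then there is a real polynomial $R$ of degree greater than $k_v+J$, with zeros in $\Omega_v$, such that $\Phi_v/R$ is holomorphic in $\Omega_v$.

Choose a nonzero real polynomial $R_1$ of degree at most $J-1$ such that $R_1\Phi_u/R\ge0$ on $\Delta_e$ for each of these edges $e=(u\to v)$. This uses one zero per sign change and at most one per gap between the intervals. Since $R_1\Phi_v/R=O(z^{-2})$, contour integration gives
$$\sum_e\int \frac{R_1\Phi_u}{R}\,d\sigma_e=0,$$
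a contradiction. The second claim follows by summing over $v$, since $T$ has one more vertex than edges. ∎

For a subtree $T$ that no edge leaves,
$$\sum_{v\in T}m_v(N)=1-\sum_{e\text{ entering }T}(N_e+1). \tag{3}$$

**Proposition 4.** *The space $\mathcal L(m(N))$ is one-dimensional. Its generator has the form*
$$\Psi_v=c_v\prod_{\mathrm{Out}(v)}Q_e\prod_{\mathrm{In}(v)}\frac{h_e}{Q_e},\qquad c_v\ne0. \tag{4}$$
*Here $Q_e$ is monic of degree $N_e$ with simple zeros inside $\Delta_e$, and $h_e=\hat\tau_e$ for a probability measure $\tau_e$ on $\Delta_e$.*

*Proof.* A nonzero solution exists because $\sum m_v=1$. By (3) and Lemma 3, it has $T=V$ and excess zero, and all the inequalities in Lemma 3 are equalities. Thus $k_v=m_v-1$ and $m(N^*)=m(N)$. On a tree this gives $N^*=N$. The only zeros are the simple sign changes, and they define the $Q_e$. Two independent solutions would have a combination of lower order at infinity, so the dimension is one.

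Let $H=\Psi_v\prod_{\mathrm{In}(v)}Q_e/\prod_{\mathrm{Out}(v)}Q_e$ and $k=|\mathrm{In}(v)|$. Then $H\sim cz^{-k}$ with $c\ne0$. If $k=0$, then $H$ is constant.

If $k\ge1$, then $H$ is the Cauchy transform of a measure that has constant sign on each incoming interval. Choose a real polynomial $R$, with at most one zero in each of the $k-1$ gaps and no other zeros, that makes this measure positive. Then $RH$ is the Cauchy transform of a positive measure. Hence it has exact order $1/z$, and $R$ has a zero in every gap. Since $RH$ increases in each gap, its argument off the intervals is known. The exponential representation gives
$$H=c\prod_{\mathrm{In}(v)} h_e,\qquad h_e(z)=\frac1{\max\Delta_e-z}\exp\Big(\frac1\pi\int_{\Delta_e}\frac{\arg (RH)(t+i0)}{t-z}\,dt\Big).$$
Each $h_e$ is Herglotz, is real and holomorphic on $\mathbb R\setminus\Delta_e$, and behaves like $-1/z$. So it has the stated form. ∎

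For $e=(u\to v)$, formula (4) gives
$$\Psi_u=Q_eX_e^-,\qquad \Psi_v=X_e^+h_e/Q_e,$$
where $X_e^\pm$ are holomorphic and zero-free in a fixed neighbourhood of $\Delta_e$, and real on $\Delta_e$. Put $w_e=X_e^-/X_e^+$. By (1),
$$d\tau_e=Q_e^2w_e\,d\sigma_e,\qquad \frac{h_e}{Q_e}=(Q_ew_e\sigma_e)^\wedge,\qquad \frac{\Psi_v}{\Psi_u}=\frac{h_e}{Q_e^2w_e}. \tag{5}$$
So $w_e>0$ and $X_e^-X_e^+>0$ on $\Delta_e$. Since $h_e/Q_e=O(z^{-N_e-1})$, the polynomial $Q_e$ is orthogonal for $w_ed\sigma_e$, and it has norm one.

Now let $\Psi,\tilde\Psi$ be generators for $m(N)$ and $m(N)+\mathbf 1_p-\mathbf 1_q=m(\tilde N)$. Here $|\tilde N_e-N_e|\le1$. We assume either that all $N_e\ge1$, or that we are in Example A with $p=0$. Tildes mark objects attached to $\tilde\Psi$, and $f_s=\tilde\Psi_s/\Psi_s$. For an edge $e=(u\to v)$ define
$$W=\Psi_u\tilde\Psi_v-\tilde\Psi_u\Psi_v=\Psi_u\Psi_v(f_v-f_u).$$
By (1), $W$ is holomorphic near $\Delta_e$ and real on it. Also
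$$f_uf_v=\frac{\tilde h_e}{h_e}\cdot\frac{\tilde X_e^-\tilde X_e^+}{X_e^-X_e^+}. \tag{6}$$

**Lemma 5.** *(a) For each vertex $s$, either $f_s$ or $-f_s$ is Herglotz. The zeros of $Q_e$ and $\tilde Q_e$ strictly interlace.*

*(b) Let $N_e\ge1$, and choose the sign of $\tilde\Psi$ so that $f_u$ is Herglotz. Then $-f_v$ is Herglotz, and $W>0$ inside $\Delta_e$. Almost everywhere on $\Delta_e$, the boundary values from above satisfy*
$$\arg h_e=\arg\frac1{f_v-f_u},\qquad \arg\tilde h_e=\arg\frac{f_uf_v}{f_v-f_u}. \tag{7}$$

*Proof.* (a) For real $t$, the family $\Phi=\tilde\Psi-t\Psi$ is a nonzero element of $\mathcal L(m(N)+\mathbf 1_p)$. None of its components vanishes identically. If all $N_e\ge1$, this follows from (3) and Lemma 3. In Example A it follows from $\Phi_0\not\equiv0$.

The excess of $\Phi$ is at most one, so it has no nonreal or multiple zeros. Hence $f_s$ takes no real value in $\mathbb C^+$. A common zero of $Q_e$ and $\tilde Q_e$ would be a multiple zero for a suitable $t$. Finally, the zeros and poles of $f_u$ on $\Delta_e$ alternate, because $\pm f_u$ is Herglotz.

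(b) Suppose $f_v$ is also Herglotz. Since $\tau_e',\tilde\tau_e'>0$ a.e., the boundary arguments of $h_e$ and $\tilde h_e$ lie in $(0,\pi)$ a.e. on $\Delta_e$. Taking continuous arguments in (6), we find one integer $k$ such that
$$|\arg f_u+\arg f_v-2\pi k|<\pi\quad\text{a.e. on }\Delta_e .$$
The function $f_u$ has a simple pole inside $\Delta_e$. On one side of it $\arg f_u=0$, which forces $k=0$. On the other side $\arg f_u=\pi$, which forces $k=1$. This contradiction shows that $-f_v$ is Herglotz.

Therefore $G=1/(f_v-f_u)$ and $f_uf_vG=(1/f_u-1/f_v)^{-1}$ are Herglotz. The quotient $h_e/G=W/(X_e^-X_e^+)$ is real on $\Delta_e$, and its argument lies in $(-\pi,\pi)$ a.e. This proves the first identity in (7), and the second is proved in the same way. By the exponential representation, $h_e/G$ is then positive throughout the interior of $\Delta_e$. So is $W$. ∎

## 5. Weak asymptotics and local positivity

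From now on $N/n\to\theta$, where either $\theta>0$, or we are in Example A with $p=0$ and $n=|N|$.

**Lemma 6.** *For every edge $e$ the following hold.*

*(a) The zero counting measure of $Q_e$, divided by $n$, tends to $\lambda_e$. Uniformly in a complex neighbourhood of $\Delta_e$,*
$$n^{-1}\log|w_e(z)|\to\Lambda_e(z)-2\int\log|z-t|\,d\lambda_e(t).$$

*(b) Every weak limit of $\tau_e$ is supported on $\Sigma_e$.*

*(c) Every Hausdorff limit of the zero sets of $Q_e$ lies in the convex hull of $\Sigma_e$, and has at most one point in each gap of $\Sigma_e$.*

*Proof.* (a) Pass to a subsequence along which all the normalized counting measures converge. By (4), $w_e$ is a constant times $\prod_{e'\ne e}Q_{e'}^{C_{ee'}}$ times some factors $h_{e'}^{\pm1}$ from adjacent edges. These last factors are uniformly bounded above and below in modulus near $\Delta_e$. So (T1) shows that the limit measures satisfy the equilibrium conditions, and hence they equal $\lambda$. The normalization $\int Q_e^2w_ed\sigma_e=1$ identifies the constant.

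(b) Drop the index $e$. Let $R$ be $Q$, or $Q$ with one or two zeros removed. By (a) and the principle of descent, $R^2w\to0$ uniformly on compact subsets of $\Delta\setminus\Sigma$. Taking $R=Q$ proves (b).

(c) Suppose two zeros $t_1,t_2$ lie in a fixed compact interval $I\subset\Delta\setminus\Sigma$ for infinitely many $n$. Orthogonality gives
$$\int\frac{Q^2w\,d\sigma}{(x-t_1)(x-t_2)}=0 .$$
The integral over $I$ tends to zero by the estimate in (b). The rest is at least $|\Delta|^{-2}-o(1)$, a contradiction. A zero $t_1$ staying away from the convex hull of $\Sigma$ is excluded in the same way, using $\int Q^2w\,d\sigma/(x-t_1)=0$. ∎

Fix an edge $e=(u\to v)$ with $\theta_e>0$ and drop its index. Choose the sign of $\tilde\Psi$ so that $f_u$ is Herglotz. For $\zeta\in\mathbb C^+$ define
$$S^\zeta=\hat\sigma-\frac{\tilde\Psi_v-\bar\zeta\Psi_v}{\tilde\Psi_u-\bar\zeta\Psi_u}.$$
By (1) and Lemma 5, $S^\zeta$ is holomorphic on the closed upper half of a fixed neighbourhood of $\Delta$. On $\Delta$ a direct computation gives
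$$\operatorname{Im}S^\zeta=\frac{W\operatorname{Im}\zeta}{|\tilde\Psi_u-\bar\zeta\Psi_u|^2}\ge0. \tag{8}$$

Put $\varepsilon_n=|\Psi_v/\Psi_u|+|\tilde\Psi_v/\tilde\Psi_u|$. By (5) and Lemma 6, $\varepsilon_n\le e^{-n\Lambda+o(n)}$ locally uniformly for $y>0$ near $\Delta$. We have the two expressions
$$\hat\sigma-S^\zeta=\frac{f_u\,\tilde\Psi_v/\tilde\Psi_u-\bar\zeta\,\Psi_v/\Psi_u}{f_u-\bar\zeta}=\frac{\Psi_v}{\Psi_u}\Big(1+\frac{f_v-f_u}{f_u-\bar\zeta}\Big).$$
They show that the bound
$$|S^\zeta-\hat\sigma|\le Cy^{-2}\varepsilon_n \tag{9}$$
holds in two situations. By the first expression, it holds for each fixed $\zeta$. By the second and (T3), it holds uniformly in $\zeta$ if $f_u$ and $-f_v$ converge to Herglotz functions.

**Lemma 7.** *Let $x_0$ be a bulk point. There is a disc $D$ centred at $x_0$, with upper half $D^+$, such that $\Lambda>0$ in $D^+$ and the following holds. If $S_n=S^{\zeta_n}$ satisfies (9) with a constant independent of $n$, then*
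$$S_n\to\hat\sigma\ \text{ locally uniformly in }D^+,\qquad \inf_{D^+}\operatorname{Im}S_n\ge-o(1).$$

*Proof.* Take $x_0=0$. Choose $L$ so that $\lambda'$ is bounded below by a positive constant on $[-4L,4L]$. Then
$$\partial_y\Lambda=2\int \frac{y\,d\lambda(t)}{|z-t|^2}+O(y).$$
So $\Lambda\ge cy$ for $|x|\le3L$ and small $y>0$, with $c>0$. By (9), $S_n\to\hat\sigma$ locally uniformly there.

The map $t\mapsto\log|\cdot-t|$ is continuous into $L^1[-3L,3L]$. So Lemma 6 shows that $n^{-1}\log(Q^2w)$ and $n^{-1}\log(\tilde Q^2\tilde w)$ tend to $\Lambda=0$ in this space. Choose $x_n^\pm\in\pm[2L,3L]$ at which both are $o(1)$.

Consider the rectangle with base $[x_n^-,x_n^+]$ and small fixed height $\delta\le L/4$. We have $|Q(x+iy)|\ge|Q(x)|$ and $|h|\le1/y$, and the limit of $n^{-1}\log|w|$ is smooth and even in $y$. Therefore
$$\varepsilon_n\le e^{-nc\delta+o(n)}\ \text{ on the top},\qquad \varepsilon_n\le y^{-1}e^{nC_1\delta^2+o(n)}\ \text{ on the vertical sides},$$
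with $C_1$ independent of $\delta$. Fix $\delta<c$ such that $(C_1+1)\delta^2<L^2$.

Define the entire functions
$$g_n(z)=\sqrt{n/\pi}\int_{-L}^Le^{-n(z-t)^2}dt,\qquad \varphi_n=(z-x_n^-)^4(z-x_n^+)^4g_n .$$
We have $0\le g_n\le1$ on $\mathbb R$ and $|g_n|\le e^{ny^2}$ everywhere. For $|x|\ge2L$ we have $|g_n|\le e^{n(y^2-L^2)}$. On $|z|\le L/3$ we have $g_n\to1$ uniformly. With (9), these bounds show that $\varphi_n(S_n-\hat\sigma)\to0$ uniformly on the top and the vertical sides.

Now put
$$H_n(z)=\varphi_n(z)S_n(z)+\int\frac{\varphi_n(t)-\varphi_n(z)}{t-z}\,d\sigma(t)=\varphi_n(S_n-\hat\sigma)+(\varphi_n\sigma)^\wedge .$$
The first form shows that $H_n$ is holomorphic on the closed rectangle, with $\operatorname{Im}H_n\ge0$ on the base. The second shows that $\operatorname{Im}H_n\ge-o(1)$ on the other sides. By the maximum principle, $H_n+i$ has positive imaginary part in the rectangle for large $n$.

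On $|z|\le L/4$, the functions $\varphi_n$ and $1/\varphi_n$ and the integral in the first form are uniformly bounded. Hence $H_n(i\delta/2)$ is bounded. By (T3), $|H_n|\le C/y$ in the upper half of $|z|\le\delta/2$, and so $|S_n|\le C/y$ there.

Finally, let $U_n=\max(-\operatorname{Im}S_n,0)$ for $y>0$, and $U_n=0$ for $y\le0$. By (8), $U_n$ is continuous and subharmonic. By Lemma 1, the $U_n$ are uniformly bounded on $|z|\le\delta/4$. They tend to zero pointwise, because $\operatorname{Im}\hat\sigma>0$. The sub-mean inequality and dominated convergence give $U_n\to0$ uniformly on $D=\{|z|<\delta/8\}$. ∎

## 6. Proofs of Theorems 1 and 2

We keep the edge $e$ and the sign convention of Section 5.

**Proposition 8.** *Suppose $f_u\to F_u$ and $f_v\to F_v$ locally uniformly in $\mathbb C^+$, where infinite limits are allowed. If one of $F_u$ and $-F_v$ is Herglotz, then both are. They continue analytically from above across the interior of $\operatorname{supp}\lambda_e$, and there*
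$$F_v(x+i0)=\overline{F_u(x+i0)},\qquad \operatorname{Im}F_u(x+i0)>0. \tag{10}$$

*Proof.* Fix $\zeta=t+ir\in\mathbb C^+$ and put
$$M_n=\frac{(f_u-t)(f_v-t)+r^2}{f_v-f_u}=\Big(\frac1{f_u-t}-\frac1{f_v-t}\Big)^{-1}+\frac{r^2}{f_v-f_u}.$$
These are Herglotz functions, and they converge to a Herglotz function $M$. If $F_v\equiv\infty$ then $M=F_u-t$, and if $F_u\equiv\infty$ then $M=t-F_v$. Let $\varrho_n$ and $\varrho$ be the representing measures of $M_n$ and $M$.

Multiply the numerator and denominator of $M_n$ by $\Psi_u\Psi_v$ and use (1). This gives
$$\operatorname{Im}M_n=\pi\sigma'\,|\tilde\Psi_u-\bar\zeta\Psi_u|^2/W\quad\text{a.e. on }\Delta.$$
Together with (8), we obtain
$$\operatorname{Im}M_n\cdot\operatorname{Im}S^\zeta=\pi r\sigma'\quad\text{a.e. on }\Delta .$$
By Lemma 7 and (T3), $\operatorname{Im}S^\zeta\,dx\to\pi\,d\sigma$ vaguely near each bulk point. For a small compact interval $I$ there, the Cauchy–Schwarz inequality gives
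$$\pi r\Big(\int_I\sqrt{\sigma'}\,dx\Big)^2\le\limsup_n\ \pi\varrho_n(I)\int_I\operatorname{Im}S^\zeta\,dx\le\pi^2\varrho(I)\sigma(I).$$
Divide by $|I|^2$, shrink $I$ to a point, and use $\sigma'>0$ a.e. We get
$$\operatorname{Im}M(x+i0)\ge r\quad\text{a.e. on }\operatorname{supp}\lambda. \tag{11}$$
By continuity in $\zeta$, the exceptional set can be taken independent of $\zeta$. Letting $r\to\infty$ excludes both infinite limits.

For almost every $x\in\operatorname{supp}\lambda$, the boundary values $a=F_u(x+i0)$ and $b=F_v(x+i0)$ are finite and distinct. By (11) they are not both real, and (11) reads
$$\operatorname{Im}\frac{(a-\zeta)(b-\bar\zeta)}{b-a}\ge0\quad\text{for all }\zeta\in\mathbb C^+ .$$
If $\operatorname{Im}a>0$, the left side vanishes at the interior point $\zeta=a$. Its differential must vanish there, which gives $b=\bar a$. If $\operatorname{Im}b<0$, use $\zeta=\bar b$ instead. So (10) holds almost everywhere.

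The Herglotz function $F_u-F_v$ therefore has argument $\pi/2$ a.e. on $\operatorname{supp}\lambda$. By the exponential representation, it continues across the interior of the support, with values in $i(0,\infty)$. The measures of $F_u$ and $-F_v$ sum to its measure, and they have equal densities there. So each is absolutely continuous there, with a positive real-analytic density. This gives the continuation, and (10) at every interior point. ∎

**Proof of Theorem 2.** By (4), $f_v=c_v\Pi_v$ with a constant $c_v$, where $c_p=1$ and
$$\Pi_v=\prod_{\mathrm{Out}(v)}\frac{\tilde Q_e}{Q_e}\prod_{\mathrm{In}(v)}\frac{Q_e\tilde h_e}{\tilde Q_eh_e}.$$
By interlacing, all but at most one of the zeros of $Q_e$ and $\tilde Q_e$ can be grouped in neighbouring pairs whose lengths sum to at most $|\Delta_e|$. So $\tilde Q_e/Q_e$ is uniformly bounded above and below on compact sets away from the zeros. Near infinity the same holds for $z^{N_e-\tilde N_e}\tilde Q_e/Q_e$.

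Pass to a subsequence along which these quotients, the zero sets, and the measures $\tau_e,\tilde\tau_e$ converge. We may also assume that the signs in Lemma 5 are constant and that each $c_v$ converges in $[-\infty,\infty]$. Each $\Pi_v$ then converges off the intervals at $v$ to a zero-free function with the same leading term at infinity.

In particular $F_p\sim z$, so $F_p$ is Herglotz. Apply Proposition 8 edge by edge, moving away from $p$ and changing the sign of $\tilde\Psi$ when needed. We find that every $c_v$ has a finite nonzero limit, and that $F_u(x\pm i0)=F_v(x\mp i0)$ on every cut.

By Lemma 6 and (T2), $F$ is holomorphic on $\mathcal R_\theta$ outside a finite set. This set lies over the extended real line and misses the interiors of the cuts. Near each exceptional finite point $c$, use the coordinate $z-c$, or $\sqrt{\pm(z-c)}$ at a branch point, with the sign chosen so that real coordinates lie off the cut. In this coordinate $F$ is real on the punctured real diameter, and $\operatorname{Im}F$ has constant sign in the upper half-disc. An isolated singularity of this kind is at most a simple pole, by the Herglotz representation. This proves (a).

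Now let $\theta$ be one-cut. By Lemma 6, $F_v$ has no finite poles off the cuts. It remains to exclude poles at the branch points.

Write $\Sigma_e=[c_-,c_+]$. The limits of $h_e$ and $\tilde h_e$ are Cauchy transforms of probability measures on $\Sigma_e$. By (7), (10) and (T3), both have argument $\pi/2$ a.e. on $\Sigma_e$. So both equal $-1/\sqrt{(z-c_-)(z-c_+)}$.

The second factor in (6) is a constant times a product of quotients belonging to adjacent edges. That product converges to a zero-free holomorphic function near $\Delta_e$, and the constant converges because $f_uf_v$ does. Hence $F_uF_v$ is bounded near $c_\pm$, and $F$ has no pole there.

Thus the only pole of $F$ is a simple one at infinity on sheet $p$. So $F$ is conformal, and its normalization determines it. This proves (b). ∎

**Proof of Theorem 1.** Take $p=0$ and $q=j$, so that $f_0=P_{N+\mathbf 1_j}/P_N$. If $\theta_i=0$, Lemmas 2 and 6 show that all zeros of $Q_i$ and $\tilde Q_i$ tend to $x_i$. By interlacing, $\tilde Q_i/Q_i$ then tends to $z-x_i$ if $i=j$, and to $1$ otherwise.

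The preceding proof now applies to the edges with $\theta_i>0$. Every limit $F$ is meromorphic on $\mathcal R_\theta$, with a single simple pole and $F_0\sim z$. It vanishes at infinity on sheet $j$ if $\theta_j>0$, and at $x_j$ on sheet $0$ otherwise. Hence $F=\chi-B_j$.

By (2), $f_0=z-b_{N,j}+O(1/z)$. Therefore $b_{N,j}\to B_j$.

Pass to a subsequence on which $J=\{i:N_i\ge1\}$ is fixed. Divide (2) by $P_N$, and apply the ratio limit also to the indices $N-\mathbf 1_i$. Off the intervals, this gives
$$\sum_{i\in J}a_{N,i}\Big(\frac1{\chi_0-B_i}+o(1)\Big)\to z-\chi_0 .$$
The $B_i$ are distinct because $\chi$ is injective. So the functions $1/(\chi_0-B_i)$ are linearly independent. Evaluating at $|J|$ suitable points gives $a_{N,i}\to A_i$ for $i\in J$. For $i\notin J$ we have $\theta_i=0$, and so $a_{N,i}=0=A_i$. ∎

## 7. Proof of Theorem 3

### The kernel

The edges whose intervals contain a given real point have no common vertices. Near that point, (1) gives
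$$Y=Y_0\,\mathcal U \tag{12}$$
with $Y_0$ holomorphic. Here $\mathcal U$ has a block $\begin{pmatrix}1&\hat\sigma_e\\0&1\end{pmatrix}$ in positions $(u,v)$ for each such edge $e=(u\to v)$, and is the identity elsewhere.

At infinity, $Y$ is a constant invertible matrix times $(I+O(1/z))\operatorname{diag}(z^{m^0_s})$. So $\det Y$ is entire with a finite nonzero limit, and hence constant. By (12), column $u$ of $Y$ and row $v$ of $Y^{-1}$ are holomorphic near $\Delta_e$. Therefore $K_n$ is holomorphic near $\Delta_e\times\Delta_e$.

For nonreal $t$, consider the functions
$$\Phi_s(z)=\frac{(Y(t)^{-1}Y(z))_{vs}}{z-t}. \tag{13}$$
They satisfy (1) with $m=m^0$, except that $\Phi_v$ has a simple pole at $t$ with residue one. In other words, the measure $\Phi_ud\sigma_e$ in the formula for $\Phi_v$ is replaced by $K_n(\cdot,t)d\sigma_e-\delta_t$. By continuity this remains true for $t\in\Delta_e$.

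In Example B, with $|\nu_1|=|\nu_2|$, this says that $K_n(\cdot,t)\in\mathcal H_1$ and that $\int K_n(x,t)g(x)\,d\sigma_0(x)=g(t)$ for $g\in\mathcal H_2$. In Example A, for the edge $0\to i$, it says that $K_n(\cdot,t)$ is a polynomial of degree less than $|N|$, with $\int K_n(x,t)x^kd\sigma_j=\delta_{ij}t^k$ for $k<N_j$. These reproducing properties characterize the kernels named in Section 2.

### Step 1: reduction to two solutions

Take $\Psi=\Psi^v$ and $\tilde\Psi=\Psi^u$. Rescaling the rows of $Y$ does not change $K_n$, so we normalize $\Psi^p_p/\Psi_p\sim z$ for $p\ne v$. Then $f_u$ is Herglotz. Put $\gamma_n=\sqrt W$.

It suffices to prove (a) along a further subsequence of any given subsequence. By Theorem 2 we may assume that all entries of
$$\mathbf F=(\Psi^p_s/\Psi_s)_{p,s}$$
converge. Row $v$ consists of ones. All other entries, and their limits, are Herglotz up to sign. So $\mathbf F=O(1/|y|)$ on bounded sets, uniformly in $n$.

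By (4), $\prod_s\Psi_s$ is a constant times $\prod_{e'}h_{e'}$. Also $\det\mathbf F\sim z^{|V|-1}$. Hence
$$|\det\mathbf F|^{-1}=\prod_{e'}|h_{e'}|\le|y|^{-|E|}.$$

Let $Z=\begin{pmatrix}\Psi_u&\Psi_v\\ \tilde\Psi_u&\tilde\Psi_v\end{pmatrix}$ and $\mathbf f=\begin{pmatrix}1&1\\f_u&f_v\end{pmatrix}$. Let the subscript $e$ select the rows or columns $u,v$. Define
$$\Gamma=Y_{\cdot,e}Z^{-1}=\mathbf F_{\cdot,e}\,\mathbf f^{-1},\qquad \Gamma_*=Z(Y^{-1})_{e,\cdot}=\mathbf f\,(\mathbf F^{-1})_{e,\cdot}.$$
The determinant $W$ of $Z$ has no zeros in the disc $D$ of Lemma 7, by Proposition 4 and Lemma 5. So (12) shows that $\Gamma$ and $\Gamma_*$ are holomorphic in $D$. The second expressions show that they are $O(|y|^{-k})$ for a fixed $k$. By Lemma 1, applied to the logarithms of their entries' moduli, they are uniformly bounded near $x_0$.

Since $\Gamma_*\Gamma=I$, it follows that
$$(Y(x_2)^{-1}Y(x_1))_{e,e}=Z(x_2)^{-1}\big(I+O(x_1-x_2)\big)Z(x_1).$$
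Put
$$K^0(x_1,x_2)=\frac{\tilde\Psi_u(x_1)\Psi_u(x_2)-\Psi_u(x_1)\tilde\Psi_u(x_2)}{(x_1-x_2)\gamma_n(x_1)\gamma_n(x_2)},\qquad \mathcal N=\frac{\Psi_u^2+\tilde\Psi_u^2}{W}.$$
Taking the $(v,u)$ entry gives, for real $x_1,x_2$ near $x_0$,
$$\frac{\gamma_n(x_2)}{\gamma_n(x_1)}K_n(x_1,x_2)=K^0(x_1,x_2)+O\big(\sqrt{\mathcal N(x_1)\mathcal N(x_2)}\big). \tag{14}$$

We claim that
$$\mathcal N(t_n)=o\big(K^0(t_n,t_n)\big)\quad\text{for every real sequence }t_n\to x_0. \tag{15}$$
To see this, consider the Herglotz function
$$G(z)=\frac{\Psi_u(t_n)+\tilde\Psi_u(t_n)f_u(z)}{\tilde\Psi_u(t_n)-\Psi_u(t_n)f_u(z)}.$$
It is obtained from $f_u$ by a hyperbolic rotation about $i$. Its measure has an atom of size $\mathcal N(t_n)/K^0(t_n,t_n)$ at $t_n$. This atom is at most $y|G(t_n+iy)|$ for every $y>0$. By (10), $F_u(x_0+iy)$ stays in a compact subset of $\mathbb C^+$ for $0<y\le1$. So the upper limit of the atoms is at most $Cy$. Letting $y\to0$ proves (15).

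### Step 2: a local transfer matrix

The bound (9) now holds uniformly in $\zeta$. Hence Lemma 7 gives $\operatorname{Im}S^\zeta\ge-o(1)$ in $D^+$, uniformly in $\zeta$. Write $g^\#(z)=\overline{g(\bar z)}$.

Let $\eta\in\mathbb C^+$. The estimates below are uniform in $\eta$ as long as $\operatorname{Im}\eta$ is bounded below by a positive constant. By (8), the map $\zeta\mapsto S^\zeta(x_0)$ is an anti-Möbius bijection of $\mathbb C^+$. Choose $\zeta_0$ with $S^{\zeta_0}(x_0)=\eta$.

For a multiple $\Phi$ of $\tilde\Psi-\bar\zeta_0\Psi$, define
$$\alpha=\frac{\Phi_v-(\hat\sigma-\bar\eta)\Phi_u}{\sqrt W},\qquad \beta=\frac{\Phi_v-(\hat\sigma-\eta)\Phi_u}{\sqrt W}.$$
These functions are holomorphic in $D$, and $\beta(x_0)=0$. Choose the multiple so that $\alpha(x_0)=1$. Changing basis from $(\Psi,\tilde\Psi)$ to $(\Phi,\Phi^\#)$ in the determinants defining $W$ and $K^0$ gives
$$\alpha\alpha^\#-\beta\beta^\#=1,\qquad K^0(x_1,x_2)=\frac{\mathcal E^\#(x_1)\mathcal E(x_2)-\mathcal E(x_1)\mathcal E^\#(x_2)}{2i\operatorname{Im}\eta\,(x_1-x_2)},\quad \mathcal E=\alpha-\beta. \tag{16}$$

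As $\omega$ ranges over the open unit disc, $\Phi+\omega\Phi^\#$ ranges, up to scalars, over all $\tilde\Psi-\bar\zeta\Psi$ with $\zeta\in\mathbb C^+$. For corresponding $\omega$ and $\zeta$,
$$\frac{\beta+\omega\alpha^\#}{\alpha+\omega\beta^\#}=\frac{S^\zeta-\eta}{S^\zeta-\bar\eta}. \tag{17}$$
For large $n$ the right side has modulus at most $2$ throughout $D^+$. The left side is a Möbius function of $\omega$ with determinant one. So it has no pole in the unit disc, and its value $\beta/\alpha$ and derivative $\alpha^{-2}$ at $\omega=0$ have modulus at most $2$. With (16), this gives
$$|\alpha|^2\ge\tfrac12,\qquad|\beta|\le2|\alpha|,\qquad|\beta^\#|\le|\alpha|,\qquad|\alpha^\#|\le4|\alpha|\quad\text{in }D^+. \tag{18}$$
For fixed $z\in D^+$, (9) shows that the range of (17) has diameter at most $e^{-n\Lambda(z)+o(n)}$. Cauchy's estimate at $\omega=0$ gives
$$\log|\alpha(z)|\ge\tfrac n2\Lambda(z)-o(n). \tag{19}$$

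### Step 3: the microscopic limit

By Fatou's theorem, $\operatorname{Im}\hat\sigma$ has nontangential limit $\pi\kappa$ at $x_0$. Put $\eta(\rho)=\hat\sigma(x_0+i\rho)$. As $\rho\to0$,
$$\operatorname{Im}\eta(\rho)\to\pi\kappa,\qquad \hat\sigma(x_0+\rho z)-\eta(\rho)\to0\ \text{ locally uniformly in }\mathbb C^+. \tag{20}$$
Also $|\eta(\rho)|=O(\log(1/\rho))$, because $|\hat\sigma'(z)|\le\operatorname{Im}\hat\sigma(z)/y$.

Form $\alpha$ and $\beta$ with $\eta=\eta(\rho)$, and put
$$\Theta_n(\rho)=\max_{|z-x_0|\le\rho}\big(|\alpha-1|+|\beta|\big).$$
This is continuous in $\rho$. For fixed $n$, the coefficients of $\Phi$ in the basis $\Psi,\tilde\Psi$ are $O(1+|\eta|)$. So $\Theta_n(\rho)=O(\rho\log^2(1/\rho))$ as $\rho\to0$. For fixed small $\rho$, (19) gives $\Theta_n(\rho)\to\infty$. Hence there are $\rho_n\to0$ with $\Theta_n(\rho_n)=1$.

Take $\eta=\eta(\rho_n)$, and set $\alpha_n(z)=\alpha(x_0+\rho_nz)$ and $\beta_n(z)=\beta(x_0+\rho_nz)$. By (18), $\log(\sqrt2|\alpha_n|)$ is nonnegative and harmonic on half-discs that exhaust $\mathbb C^+$. It is bounded at $i$. For each $R\ge1$ and large $n$, (T3) and (18) therefore give
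$$\log\max(|\alpha_n|,|\beta_n|)\le CR^2/|y|\qquad(|z|\le R),$$
with an absolute constant $C$. By Lemma 1, the left side is at most $8CR$ on $|z|\le R/2$.

Along a subsequence, $\alpha_n$ and $\beta_n$ thus converge to entire functions $\alpha_\infty$ and $\beta_\infty$ of exponential type. The limits satisfy (18) and the first identity in (16).

For $z\in D^+$, the choice $\zeta=\overline{f_v(z)}$ gives $S^\zeta(z)=\hat\sigma(z)$. Inserting this in (17) and using (20), we obtain
$$|\beta_\infty|\le|\alpha_\infty^\#|\quad\text{in }\mathbb C^+ .$$
So a zero of $\alpha_\infty^\#$ in $\mathbb C^+$ would contradict (16). By (18), $\alpha_\infty$ has no zero in the closed upper half-plane either.

Thus $\alpha_\infty$ is zero-free and of exponential type, with $\alpha_\infty(0)=1$. Hence it is an exponential function. On the real line, $|\alpha_\infty|^2=1+|\beta_\infty|^2\ge1$. It follows that
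$$\alpha_\infty(z)=e^{-ic_0z}\ \text{ with }c_0\text{ real},\qquad\beta_\infty=0 .$$
We have $c_0\ge0$ by (18), and $c_0\ne0$ because $\Theta_n(\rho_n)=1$.

By (16), locally uniformly,
$$\rho_nK^0(x_0+\rho_nz_1,x_0+\rho_nz_2)\to\frac{\sin c_0(z_1-z_2)}{\pi\kappa\,(z_1-z_2)} .$$
By (15), the error in (14) is $o(1/\rho_n)$ on this scale. So $\rho_nd_n\to c_0/\pi$, and the sine-kernel limit follows.

### Step 4: the density

Let $r$ be the radius of $D$. By (T3), the function
$$y\mapsto\frac{1-y^2/r^2}{y}\,\log\big(\sqrt2\,|\alpha(x_0+iy)|\big)$$
is nonincreasing. Compare its values at $\rho_nR$ and at a fixed $y$, and use (19):
$$\Big(c_0+\frac{\log\sqrt2}R\Big)\liminf\frac1{n\rho_n}\ge\Big(1-\frac{y^2}{r^2}\Big)\frac{\Lambda(x_0+iy)}{2y}.$$
The right side tends to $\pi\lambda_e'(x_0)$ as $y\to0$. Letting $R\to\infty$ gives $\liminf d_n/n\ge\lambda_e'(x_0)$. This completes the proof of (a).

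For (b), we first show that $K_n(t,t)\ge0$ on $\Delta_e$. Suppose $K_n(t,t)<0$. Then (13) is a nonzero element of $\mathcal L(m^0)$ for the system in which $\sigma_e$ is replaced by $\sigma_e+|K_n(t,t)|^{-1}\delta_t$. But $\mathcal L(m^0)=\{0\}$ for every tree system, because the generator of $\mathcal L(m^0+\mathbf 1_p)$ has maximal order at infinity. This is a contradiction.

Next let $K_n^{e}$ be the kernel of the edge $e$, and put $T_e=\int K_n^e(x,x)\,d\sigma_e(x)$. By (12) and Liouville's theorem,
$$(Y^{-1}Y')_{ss}(z)=\Big(\sum_{e\in\mathrm{In}(s)}-\sum_{e\in\mathrm{Out}(s)}\Big)\int\frac{K_n^e(x,x)\,d\sigma_e(x)}{x-z}.$$
The left side is $m^0_s/z+O(z^{-2})$. So $\sum_{\mathrm{Out}(s)}T_e-\sum_{\mathrm{In}(s)}T_e=m_s^0$ for every $s$. On a tree this forces $T_e=N_e$.

Thus $n^{-1}K_n(x,x)\,d\sigma_e$ are positive measures whose masses tend to $\theta_e=\int\lambda_e'\,dx$. By (a), their densities $g_n$ satisfy $\liminf g_n\ge\lambda_e'$ almost everywhere. Dominated convergence gives $\int(\lambda_e'-g_n)_+\,dx\to0$. Together with the convergence of the masses, this is convergence in total variation. ∎
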